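\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}

\title[Non-uniqueness beyond the first neckpinch]{Non-uniqueness of energy-dissipating solutions to mean curvature flow beyond the first neckpinch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
BV solutions to mean curvature flow which satisfy the sharp energy inequality, and more generally the De~Giorgi type varifold solutions of Hensel and Laux, are unique as long as a classical solution exists. We show that this uniqueness does not survive a neckpinch, even in the absence of fattening. For every smooth connected mean convex domain in $\R^3$ we prove a dichotomy. If the flow becomes extinct at its first singular time $T$, there is exactly one such solution. Otherwise, for every point $x$ and every time $t>T$, there are two BV solutions with the sharp energy inequality whose phases are complementary near $x$ at time $t$. These solutions have multiplicity one, and at almost every time they consist of finitely many closed analytic surfaces whose velocity equals their mean curvature. In particular, energy-dissipating BV solutions need not be Brakke flows or viscosity solutions. The proof rests on a mechanism by which a thin neck disappears while dissipating less than its area.
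\end{abstract}

\maketitle

\section{Introduction}

Mean curvature flow develops singularities, and each of its weak formulations has to answer the question of what is determined afterwards. For the level set flow of Evans and Spruck~\cite{ES} and of Chen, Giga, and Goto~\cite{CGG}, the evolution is determined unless the level set fattens, and fattening reflects a true instability of the surface~\cite{ACI}. That theory is built on the comparison principle. Formulations based on the gradient-flow structure do without it and remain meaningful for several phases. The oldest one, due to Brakke~\cite{Brakke}, allows the surface to vanish at will. The distributional, or BV, solutions of Luckhaus and Sturzenhecker~\cite{LS} prescribe the normal velocity $V$ of an evolving set $E(t)$ exactly.

Fischer, Hensel, Laux, and Simon~\cite{FHLS} discovered that the single additional requirement
\begin{equation}\label{eq:EI}
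P(E(t))+\int_0^t\int_{\partial^*E(s)}V^2\,d\Ha^{2}\,ds\le P(E(0))
\end{equation}
on the perimeter $P$ forces a BV solution to agree with the classical solution for as long as the latter exists. Hensel and Laux~\cite{HL} extended this weak-strong uniqueness principle to a much larger class of varifold solutions, defined by De~Giorgi's form of~\eqref{eq:EI}, and proved unconditional existence in that class. Both results stop at the first singular time.

It is natural to expect that uniqueness persists until the level set flow fattens, and there is evidence in this direction. Almost every level set of a viscosity solution is a BV solution satisfying~\eqref{eq:EI}, as shown by Laux and Ullrich~\cite{LU}. For mean convex data see De~Philippis and Laux~\cite{DPL}, and for general non-fattening data see Antonini, De~Rosa, Morini, and Stuvard~\cite{ADMS}. In the plane, Fischer, Hensel, Marveggio, and Moser~\cite{FHMM} carried the stability estimate of~\cite{FHLS} through the disappearance of a shrinking circle. Solutions which also satisfy Brakke's localized inequality, such as those of Stuvard and Tonegawa~\cite{ST} and of De~Gennaro and Stuvard~\cite{DGS}, stay inside the level set flow by Ilmanen's avoidance principle~\cite{Ilmanen}. To our knowledge, it has remained open whether~\eqref{eq:EI} alone has this effect.

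\medskip

In the present work we show that it does not. Uniqueness fails in the best behaved situation there is, that of a mean convex surface in $\R^3$, where the level set flow never fattens. It fails at the first singular time whenever the flow continues beyond that time. It also fails completely: afterwards, the initial datum does not determine the phase at any point of space-time. Thus, for these flows, the time horizon in the uniqueness theorems of~\cite{FHLS,HL} cannot be improved.

\medskip

The construction rests on four observations. First, the BV formulation is additive modulo two. At any time, a set may be rewritten as a symmetric difference of other sets, and these may then be evolved independently. This creates pairs of coinciding surfaces, whose area has to be paid for in~\eqref{eq:EI}.

Second, such a payment can be recovered. If two closed surfaces are very close, we exchange them along narrow bands. This does not change the region between them, but it makes their signed distance oscillate, so that the flow reduces it quickly. After infinitely many exchanges the surfaces coincide and cancel. This takes finite time and dissipates little energy.

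Third, on a thin tube the two operations yield a profit. We write a long piece of the tube as the region between two sheets which coincide, outside the tube, along a huge sphere. When the sheets cancel they return the whole sphere twice, including the part inside the tube, which was never paid for. Meanwhile each sheet loses area at the rate $16\pi$, whatever the radius of the sphere.

Finally, the profit requires an advance, and at the first singular time there is no room in~\eqref{eq:EI} to provide it. But a neckpinch leaves behind necks of all small radii. We use a sequence of them, each financed by the infinitely many smaller ones before it.

\medskip

Several ingredients have predecessors. Nucleation and annihilation of double layers are familiar from the Allen--Cahn action functional~\cite{KORV,MR}, and flows modulo two appear in~\cite{White09}. Alternating an intervention with free diffusion on finer and finer scales is the strategy of Lebeau and Robbiano~\cite{LR} for the null controllability of the heat equation. The search for necks in a horn and their removal are borrowed from flows with surgery~\cite{Perelman,HS}. The conclusion is reminiscent of the failure of energy criteria for the Euler equations~\cite{DLS}, although we do not use convex integration.

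\section{Main results}

For a set $E\subset\R^3$ of finite perimeter with indicator function $\chi$, we denote by $n$ the inner normal, so that $\nabla\chi=n|\nabla\chi|$. The mean curvature $H$ is positive on balls, and $\mathbf H=Hn$. In statements about BV solutions, sets are identified if they differ by a null set.

\begin{definition}[BV solutions]\label{def:BV}
A family $(E(t))_{t\in I}$ of uniformly bounded sets is a \emph{BV solution} on the interval $I$ if $t\mapsto\chi(\cdot,t):=\chi_{E(t)}$ is continuous in $L^1$, if $\sup_tP(E(t))<\infty$, and if there is $V\in L^2(|\nabla\chi|\,dt)$ such that
\begin{align}
\partial_t\chi+V|\nabla\chi|&=0\quad\text{in the sense of distributions},\label{eq:transport}\\
\int_I\int(I_3-n\otimes n):\nabla B\,|\nabla\chi|\,dt&=-\int_I\int Vn\cdot B\,|\nabla\chi|\,dt\label{eq:curv}
\end{align}
for all $B\in C_c^1(\R^3\times I;\R^3)$. We write $D(E;s,t):=\int_s^t\int V^2|\nabla\chi|\,dt'$ for its dissipation. A BV solution on $[0,\infty)$ is \emph{dissipative} if~\eqref{eq:EI} holds for all $t$. A BV solution is \emph{analytic} if, for almost every $t$, the reduced boundary $\partial^*E(t)$ agrees up to an $\Ha^2$-null set with a finite union of closed connected embedded real-analytic surfaces.
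\end{definition}

Dissipative BV solutions are the solutions considered in~\cite{FHLS,LU}. A \emph{De~Giorgi type varifold solution} \cite[Definition~1]{HL}, with unit surface tension, consists of phases $\chi(\cdot,t)$ and oriented varifolds $\mu_t$ with mass measure $\omega_t$ and first moment $\nabla\chi(\cdot,t)$. One requires a velocity $V\in L^2(d\omega_t\,dt)$ with $\partial_t\chi+V\omega_t=0$, a generalized mean curvature $\mathbf H\in L^2(d\omega_t\,dt)$, and
\begin{equation}\label{eq:DG}
\omega_t(\R^3)+\frac12\int_0^t\int\big(V^2+|\mathbf H|^2\big)\,d\omega_s\,ds\le\omega_0(\R^3)\quad\text{for almost every }t.
\end{equation}
Every dissipative BV solution is such a solution, with $\mu_t=|\nabla\chi(\cdot,t)|\otimes\delta_n$.

We denote the level set flow of a compact set $K$ by $F_t(K)$.

\begin{theorem}[Uniqueness ends at the first neckpinch]\label{thm:main}
Let $K_0\subset\R^3$ be a compact connected domain with smooth boundary and $H>0$. Let $K_t:=F_t(K_0)$, and let $T$ be the first singular time.
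\begin{enumerate}[(i)]
\item If $K_t=\emptyset$ for all $t>T$, then $(K_t)$, with multiplicity one, is the only De~Giorgi type varifold solution starting from $K_0$ with multiplicity one.
\item Otherwise, there are constants $c,\tau_0>0$ with the following property. For every $x_*\in\R^3$ and every $t_*>T$ there are two dissipative analytic BV solutions $E$ and $E'$, both equal to $K_t$ for $t\le T$, such that
\[
E(t_*)\sd E'(t_*)\ \text{ contains a neighborhood of }x_*.
\]
Both solutions satisfy the strict energy inequality
\begin{equation}\label{eq:strict}
P(E(t))+D(E;0,t)\le P(K_0)-c\min\{t-T,\tau_0\}\quad\text{for all }t>T.
\end{equation}
\end{enumerate}
\end{theorem}

Alternative~(i) covers convex bodies. Alternative~(ii) covers mean convex dumbbells with a thin neck~\cite{Grayson,AAG}. If $x_*$ lies outside the convex hull of $K_0$, then one of the two solutions leaves this convex hull. Its interface is therefore not contained in the level set flow of $\partial K_0$, and it is not a Brakke flow.

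For varifold solutions, not even an energy identity restores uniqueness.

\begin{corollary}\label{cor:equality}
The phases $E$ and $E'$ in Theorem~\ref{thm:main}(ii) are also the phases of De~Giorgi type varifold solutions with the same initial data for which~\eqref{eq:DG} is an equality for almost every $t$. In particular, De~Giorgi's inequality holds for these solutions between almost every pair of times.
\end{corollary}

The core of the proof is a statement about a single neck. Following White~\cite{White}, we call a compact set $K$ \emph{mean convex} if $F_t(K)\subset\inte K$ for all $t>0$. With coordinates $(x,y,z)$ and a parameter $\Lambda$, we set
\[
\mathcal C:=\{x^2+z^2\le1\},\qquad O:=\{x^2+z^2<4,\ |y|<\Lambda+1\}.
\]
We say that $K$ \emph{has an $\eps$-neck} if, within $\{x^2+z^2\le9,\ |y|\le\Lambda+4\}$, it is the region enclosed by a normal graph over $\partial\mathcal C$ with $C^1$-norm at most $\eps$.

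\begin{theorem}[Anomalous extinction of a neck]\label{thm:neck}
There are universal constants $\Lambda\ge100$, $\eps_*\in(0,10^{-5}]$, $\tau$, and $C_*$ with the following property. Let $K$ be mean convex with an $\eps_*$-neck, and let $Z:=K\cap\overline O$. Then there is an analytic BV solution $X$ on $[0,\tau]$, contained in $B_{C_*}(0)$, with $X(0)=Z$, $X(\tau)=\emptyset$, and
\begin{align}
P(X(t))+D(X;0,t)&\le P(Z)+C_*\quad\text{for all }t\in[0,\tau],\label{eq:advance}\\
D(X;0,\tau)&\le P(Z)-\Lambda.\label{eq:profit}
\end{align}
\end{theorem}

\begin{rem}
Taking products with a flat torus gives non-uniqueness in $\R^3\times\mathbb T^{d-3}$ for every $d\ge3$. The varifolds in Corollary~\ref{cor:equality} do not have multiplicity one, and the BV solutions in Theorem~\ref{thm:main} satisfy the energy inequality only from the initial time, as the definitions in~\cite{FHLS,HL,LU} require. We do not know whether uniqueness holds if one imposes multiplicity one together with the energy inequality between all pairs of times.
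\end{rem}

\subsection*{Structure of the paper}
Section~\ref{sec:elementary} contains the superposition principle and the solutions to which it will be applied. In Section~\ref{sec:neck} we prove Theorem~\ref{thm:neck}. In Section~\ref{sec:cuts} we remove infinitely many necks from a mean convex flow. Theorem~\ref{thm:main} and Corollary~\ref{cor:equality} are proved in Section~\ref{sec:proof}.

\section{Superposition of elementary solutions}\label{sec:elementary}

\begin{lemma}[Superposition and concatenation]\label{lem:super}
\begin{enumerate}[(i)]
\item If $E_1$ and $E_2$ are analytic BV solutions on $I$, then so is $E:=E_1\sd E_2$, and
\[
P(E(t))\le P(E_1(t))+P(E_2(t)),\qquad D(E;s,t)\le D(E_1;s,t)+D(E_2;s,t).
\]
\item Let $(E(t))_{t\in I}$ be uniformly bounded and continuous in $L^1$, with bounded perimeters. Suppose that $E$ is an analytic BV solution on every compact interval avoiding a given closed countable set, and that the total dissipation is finite. Then $E$ is an analytic BV solution on $I$.
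\end{enumerate}
\end{lemma}

\begin{proof}
(i) Two closed connected analytic surfaces either coincide or meet in an $\Ha^2$-null set. Hence, for almost every $t$, the first variation of $\partial^*E_i(t)$ is the sum of the first variations of its surfaces, and~\eqref{eq:curv} says that $V_in_i$ is their classical mean curvature vector $\mathbf H$.

Up to a null set, the reduced boundary of a symmetric difference is the symmetric difference of the reduced boundaries, and the normals agree up to sign \cite[Chapter~16]{Maggi}. Applied in space, this shows that $\partial^*E(t)$ consists of those surfaces which occur for exactly one index $i$. We obtain~\eqref{eq:curv} with $V:=\mathbf H\cdot n$, as well as both inequalities.

Equation~\eqref{eq:transport} for $E_i$ reads $\partial_t\chi_i=-\mathbf H\cdot\nabla\chi_i$. It says that $E_i$ has locally finite perimeter in space-time and that its space-time normal is orthogonal to $(\mathbf H,1)$. This condition does not depend on the sign of the normal. By the same fact on reduced boundaries, now applied in space-time, it passes to $E$. This is~\eqref{eq:transport}.

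(ii) Only~\eqref{eq:transport} needs an argument. For $\zeta\in C^1_c(\R^3)$, the function $t\mapsto\int\chi\zeta\,dx+\int^t\int V\zeta|\nabla\chi|\,ds$ is continuous, and locally constant outside a closed countable set. Hence it is constant.
\end{proof}

A compact set $A$ is called \emph{$(M,r)$-Lipschitz} if for every $p\in\partial A$ it agrees in $B_r(p)$, in suitable Euclidean coordinates, with the subgraph of an $M$-Lipschitz function.

\begin{lemma}[Lipschitz initial data, Ecker--Huisken~\cite{EH}]\label{lem:lip}
Every $(M,r)$-Lipschitz set $A$ is the initial datum of a smooth mean curvature flow $A(t)$, $0<t\le c_Mr^2$, with $\partial A(t)\to\partial A$ in the Hausdorff distance as $t\downarrow0$. The sets $A(t)$ are $(C_M,c_Mr)$-Lipschitz, their second fundamental forms satisfy $|\nabla^k\II|\le C_{M,k}t^{-(k+1)/2}$, and they form an analytic BV solution satisfying~\eqref{eq:EI}.
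\end{lemma}

\begin{proof}
Mollify $\chi_A$. By the coarea formula and Sard's theorem, the mollification has a smooth superlevel set with perimeter at most $P(A)$. This set inherits the local cone conditions of $A$ in slightly smaller balls. The local gradient estimate and the interior curvature estimates of~\cite{EH} give the stated existence time and bounds for its flow, independently of the mollification parameter. The flows therefore subconverge smoothly for $t>0$, and their energy identities yield~\eqref{eq:EI}. Smooth solutions are real-analytic in space at positive times.
\end{proof}

The second class of elementary solutions is provided by White's theory.

\begin{proposition}[White {\cite[Theorem~1.1 and Sections~3, 5]{White}}]\label{prop:white}
Let $K\subset\R^3$ be mean convex and $K_t:=F_t(K)$.
\begin{enumerate}[(a)]
\item The sets $K_t$ are mean convex. For $t>0$, one has $P(K_t)\le P(G)$ whenever $K_t\subset G\Subset\inte K$.
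\item For $t>0$, outside a relatively closed subset of space-time of parabolic Hausdorff dimension at most one, the sets $K_t$ are locally smooth domains moving by mean curvature.
\item The measures $\Ha^2\llcorner\partial K_t$, $t>0$, form a Brakke flow.
\end{enumerate}
\end{proposition}

We call a mean convex set $K$ \emph{admissible} if $\Ha^2(\partial K)=P(K)<\infty$. By~(a) and~(b), each $K_t$ with $t>0$ is admissible.

\begin{lemma}\label{lem:mc}
If $K$ is admissible, then $(F_t(K))_{t\ge0}$ is a dissipative analytic BV solution, and its boundary measures form a Brakke flow on $[0,\infty)$.
\end{lemma}

\begin{proof}
Continuity in $L^1$ follows from $\bigcup_{s>t}K_s=\inte K_t$, $\bigcap_{s<t}K_s=K_t$, and $|\partial K_t|=0$. By~(b), the flow is smooth at almost every time, and the singular set is $\Ha^3$-null in space-time. The dissipation is finite by~(c), so the Gauss--Green formula in space-time gives~\eqref{eq:transport}.

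Since $\Ha^2(\partial K)=P(K)$, Schmidt's theorem~\cite{Schmidt} exhausts $\inte K$ by smooth relatively compact sets whose perimeters tend to $P(K)$. Hence $P(K_t)\le P(K)$ by~(a). Together with lower semicontinuity, this shows that the boundary measures converge to $\Ha^2\llcorner\partial K$ as $t\downarrow0$. Brakke's inequality therefore extends to $t=0$, and it implies~\eqref{eq:EI}.
\end{proof}

Compact convex sets are mean convex, since they move into their interior at once. By comparison, the intersection of two mean convex sets is mean convex.

\section{Anomalous extinction of a neck}\label{sec:neck}

Let $S$ be a sphere of radius $R\ge1$ with its induced metric. For $u\colon S\to(-R,\infty)$, let $[u]$ be the closure of the star-shaped region whose radius in the direction of $p\in S$ is $R+u(p)$. The sets $[u(t)]$ move by mean curvature if and only if, with $m:=1+u/R$,
\begin{equation}\label{eq:radial}
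\partial_tu=\mathcal M[u]:=\frac1{m^2}\Big(\Delta u-\frac{\nabla^2u(\nabla u,\nabla u)}{m^2+|\nabla u|^2}\Big)-\frac1{Rm}\Big(2+\frac{|\nabla u|^2}{m^2+|\nabla u|^2}\Big).
\end{equation}
We call a solution \emph{$\delta$-flat} if $R^{-1}+R^{-1}|u|+|\nabla u|+|\nabla^2u|\le\delta$, and we abbreviate $|f|_2:=|f|+|\nabla f|+|\nabla^2f|$. In this section, $C$ denotes universal constants. If $u$ is $\delta$-flat and $\delta+\sup|\phi|_2$ is small, then
\begin{equation}\label{eq:lin}
\big|\mathcal M[u+\phi]-\mathcal M[u]-\Delta\phi\big|\le C\big(\delta+|\phi|_2\big)|\phi|_2.
\end{equation}

A \emph{weight} is a function $\Phi\colon S\to(0,1]$ such that $\log\Phi$ is $1$-Lipschitz. We use the Gaussian bounds for the heat kernel $G_t$ of $S$, which are uniform in $R\ge1$. They give $C^{-1}\Phi\le e^{t\Delta}\Phi\le C\Phi$ for $0\le t\le5$, and
\begin{equation}\label{eq:kernel}
|G_t(p,\cdot)|_2\le Ce^{-2\dist(p,\cdot)}\quad\text{for }\tfrac14\le t\le5.
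\end{equation}
In particular, if $U\subset S$ has area at most $\beta$ in every unit ball, then
\begin{equation}\label{eq:thin}
e^{t\Delta}(\Phi\chi_U)\le C\beta\Phi\quad\text{for }\tfrac14\le t\le5.
\end{equation}
Finally, $w^\gamma(p)$ and $w_\gamma(p)$ denote the supremum and the infimum of $w$ over the geodesic ball $B_\gamma(p)$.

The next lemma says that a small perturbation of a flat solution follows the heat equation, even if it initially has vertical walls.

\begin{lemma}[Linearization]\label{lem:lin}
For all $M\ge1$ and $r,\gamma\in(0,1]$ there is $\delta>0$ with the following property. Let $u$ be a $\delta$-flat solution on $[0,b]$, where $2\le b\le4$. Let $\Phi$ be a weight, $0<h\le\delta$, and $|w_\pm|\le h\Phi$. Let $A$ be an $(M,r)$-Lipschitz set with
\[
[u(0)+w_-]\subset A\subset[u(0)+w_+].
\]
Then the flow $A(t)$ of Lemma~\ref{lem:lin}'s initial datum $A$ is smooth on $(0,b]$, and
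\begin{equation}\label{eq:sandwich}
[u(t)-Ch\Phi]\subset A(t)\subset[u(t)+Ch\Phi].
\end{equation}
For $\frac14\le t\le b$ one has $A(t)=[\tilde u(t)]$, where $|\tilde u-u|_2\le Ch\Phi$ and
\begin{equation}\label{eq:heat}
e^{t\Delta}(w_-)_\gamma-C\gamma h\Phi\le\tilde u-u\le e^{t\Delta}(w_+)^\gamma+C\gamma h\Phi.
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1: Barriers.} Let $\psi$ be the average of $(w_+)^\gamma$ against a standard rotation-invariant mollifier of radius $\gamma$. Then $\psi\ge w_+$. Mollification commutes with $e^{t\Delta}$. Hence $|e^{t\Delta}\psi|\le Ch\Phi$ and $|e^{t\Delta}\psi|_2\le C\gamma^{-2}h\Phi$ for all $t\in[0,b]$. For $t\ge\frac14$, estimate~\eqref{eq:kernel} also gives $|e^{t\Delta}\psi-e^{t\Delta}(w_+)^\gamma|\le C\gamma h\Phi$. Set
\[
\phi:=e^{t\Delta}\psi+\gamma h(1+t)e^{(1+t)\Delta}\Phi.
\]
Then $(\partial_t-\Delta)\phi\ge\gamma h\Phi/C$, while the right-hand side of~\eqref{eq:lin} is at most $C\gamma^{-4}\delta h\Phi$. For small $\delta$, the function $u+\phi$ is thus a strict supersolution of~\eqref{eq:radial}, and $A\subset\inte[u(0)+\phi(0)]$. By the maximum principle, $A(t)\subset[u(t)+\phi(t)]$ as long as the flow is smooth. The lower barrier is analogous. This proves~\eqref{eq:sandwich}, and it proves~\eqref{eq:heat} once $A(t)$ is known to be a radial graph.

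\step{Step 2: The flow becomes a graph.} By Lemma~\ref{lem:lip}, the flow is smooth up to the time $t_1:=\min\{c_Mr^2,\frac1{16}\}$. Every boundary point of $A(t_1)$ is touched by an interior ball whose radius depends only on $M$ and $r$. By~\eqref{eq:sandwich}, this ball lies in $[u+Ch]$, while the point of contact is not in the interior of $[u-Ch]$. For small $\delta$, the outer normal is therefore within $\frac1{100}$ of the radial direction. Hence $A(t_1)$ is a radial graph of small slope, and in particular it is $(1,R/100)$-Lipschitz.

Since $R\ge1/\delta$, a second application of Lemma~\ref{lem:lip} continues the flow up to time $b$, with universal curvature bounds on $[\frac18,b]$. The argument with interior balls then shows that $A(t)=[\tilde u(t)]$ on this interval, where $\tilde u$ has small slope and universally bounded derivatives of every positive order. The derivatives of $u$ obey such bounds as well, by interior estimates. Thus $\tilde u-u$ solves a linear uniformly parabolic equation with universally smooth coefficients. Interior Schauder estimates and~\eqref{eq:sandwich} yield $|\tilde u-u|_2\le Ch\Phi$ on $[\frac14,b]$.
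\end{proof}

We now show that exchanging two sheets along narrow bands reduces their distance.

\begin{lemma}[Exchange of sheets]\label{lem:swap}
There are universal constants $\delta_1$ and $C_1$ with the following property. Let $u_1$ and $u_2$ be $\delta_1$-flat solutions on $[-1,2]$ with $|u_1-u_2|\le h\Phi$, where $\Phi$ is a weight and $0<h\le\delta_1$. Then there are Lipschitz sets $A_1$ and $A_2$ such that
\begin{gather}
A_1\sd A_2=[u_1(0)]\sd[u_2(0)],\label{eq:same}\\
P(A_1)+P(A_2)\le P([u_1(0)])+P([u_2(0)])+C_1h\int_S\Phi.\label{eq:walls}
\end{gather}
Their flows are smooth on $(0,2]$ and lie between $[u_1-C_1h\Phi]$ and $[u_1+C_1h\Phi]$. On $[\frac14,2]$ they are given by functions $\tilde u_1$ and $\tilde u_2$ with
\begin{equation}\label{eq:contract}
|\tilde u_i-u_1|_2\le C_1h\Phi,\qquad|\tilde u_1-\tilde u_2|\le\tfrac14h\Phi.
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1: The exchange.} Let $g:=u_2(0)-u_1(0)$. The Schauder argument above, applied on $[-1,0]$, gives $|\nabla g|\le Ch\Phi$. Let $\kappa_0$ be a small universal constant, to be fixed in Step~2. Choose $\kappa\in[\kappa_0/2,\kappa_0]$ such that $\pi R/\kappa$ is an even integer. With $\theta$ the distance from a fixed pole of $S$, define
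\[
\sigma:=(-1)^{\lfloor\theta/\kappa\rfloor},\qquad w_{1}:=\tfrac12(g+\sigma|g|),\qquad w_{2}:=\tfrac12(g-\sigma|g|),\qquad A_i:=[u_1(0)+w_i].
\]
On each band, one of the sets $A_i$ follows the outer sheet and the other follows the inner sheet. This gives~\eqref{eq:same}. The only new pieces of boundary are radial walls of height $|g|$ over the circles $\{\theta\in\kappa\mathbb N\}$. Their total area is at most $C\kappa^{-1}h\int_S\Phi$, which gives~\eqref{eq:walls}.

The circles are at mutual distance $\kappa$ and have geodesic curvature at most $1/\kappa$. Let $U$ be the closed cone, with vertex at the center of $S$, over $\{\sigma=1\}$. Then
\[
A_1=[\min\{u_1,u_2\}(0)]\cup\big([\max\{u_1,u_2\}(0)]\cap U\big).
\]
Consider a ball of radius $\kappa/C$ centered on $\partial A_1$ which meets a wall, and the direction which points at $45^\circ$ towards the center of $S$ and into $U$. Within this ball, each of the three sets on the right is preserved under motion in a fixed cone around this direction. So is $A_1$. Thus $A_1$ is $(C,\kappa/C)$-Lipschitz, independently of the height of the walls, and the same holds for $A_2$.

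\step{Step 2: Decay of the distance.} We apply Lemma~\ref{lem:lin} to $A_i$ with $u=u_1$, $w_\pm=w_i$, and $\gamma=\kappa_0^2$. This gives every assertion except for the second inequality in~\eqref{eq:contract}.

Outside the $\gamma$-neighborhood of the circles we have $(w_i)^\gamma-(w_i)_\gamma\le C\gamma h\Phi$. Inside it, this difference is at most $Ch\Phi$. The neighborhood has area at most $C\gamma/\kappa$ in every unit ball. By~\eqref{eq:thin} and~\eqref{eq:heat},
\[
|\tilde u_1-\tilde u_2|\le|e^{t\Delta}(\sigma|g|)|+C\kappa_0h\Phi\quad\text{for }\tfrac14\le t\le2.
\]
We have $\sigma=\nabla\cdot\xi$ for the vector field
\[
\xi:=\frac1{\sin(\theta/R)}\int_0^\theta\sigma(\theta')\sin(\theta'/R)\,d\theta'\ \partial_\theta.
\]
For $\theta\le\pi R/2$, the second mean value theorem gives $|\xi|\le\kappa$. The same bound holds on the other hemisphere, because $\sigma$ is odd with respect to the equator. Integrating by parts and using~\eqref{eq:kernel}, we find
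\[
|e^{t\Delta}(\sigma|g|)(p)|\le\kappa\int_S\big|\nabla\big(G_t(p,\cdot)|g|\big)\big|\le C\kappa h\Phi(p).
\]
The constants $C$ in this step do not depend on $\kappa_0$. We fix $\kappa_0$ so small that~\eqref{eq:contract} follows, and then we choose $\delta_1$ according to Lemma~\ref{lem:lin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neck}]
We will fix four universal parameters in the following order: $\gamma$ small, $\lambda$ large, $\Lambda:=400\lambda^2$, and $R$ large. The constants $C$ do not depend on any of them.

\step{Step 1: Trimming the neck.} Let $a:=1-10^{-4}$ and $Q:=[-a,a]\times[-\Lambda,\Lambda]$, and define
\[
\Pi:=\big\{|z|\le100\min\{a-|x|,\Lambda-|y|\}\big\},\qquad G:=Z\cap\Pi.
\]
If $\eps_*$ is small, then
\[
G=\{(x,y)\in Q,\ f^-(x,y)\le z\le f^+(x,y)\},
\]
where $f^-\le0\le f^+$ are universally Lipschitz and vanish on $\partial Q$.

The polyhedron $\Pi$ is an intersection of eight half-spaces. Cutting $Z$ successively by their boundary planes decomposes it into $G$ and sets $Y_1,\dots,Y_8$. Each $Y_i$ is the intersection of $K$ with a compact convex set, and is therefore mean convex. It is admissible because the planes meet the boundary of the neck transversally.

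Four of the planes are parallel to the $y$-axis, at distance at least $1-1.5\cdot10^{-4}$ from it. Each of them meets $Z$ within a strip of width $0.04$. Each of the other four planes meets $Z$ in a set of area at most $4$. Therefore
\begin{equation}\label{eq:trim}
P(G)+\sum_{i=1}^8P(Y_i)\le P(Z)+0.64(\Lambda+1)+32\le P(Z)+\Lambda.
\end{equation}

\step{Step 2: Two sheets.} Let $S$ be the sphere of radius $R$, centered on the negative $z$-axis, which meets the plane $\{z=0\}$ in a circle of radius $2\Lambda$. Let $N$ be the part of the enclosed ball that lies in $\{z\le0\}$. Its flat face contains $Q$. We set
\[
A_1:=N\cup G,\qquad A_2:=\overline{N\setminus G}.
\]
Then $A_1\sd A_2=G$. Over $Q$, the boundaries of $A_1$ and $A_2$ are the graphs of $f^+$ and $f^-$, and elsewhere both agree with $\partial N$. Hence these sets are $(C,R/100)$-Lipschitz, and
\begin{equation}\label{eq:start}
P(A_1)+P(A_2)=2P(N)-2|Q|+P(G)\le8\pi R^2-7\Lambda+P(G).
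\end{equation}

Let $\Gamma\subset S$ be the radial projection of the segment $\{x=z=0,\ |y|\le\Lambda\}$, and let
\[
\Phi:=e^{-\dist(\cdot,\Gamma)/\lambda},\qquad\text{so that}\qquad\int_S\Phi\le C\lambda\Lambda.
\]
This function is a weight after rescaling by any length $\ell\le\lambda$. The cap which was removed from the ball has thickness at most $C\Lambda^2/R$ and lies over $\{\dist(\cdot,\Gamma)\le3\Lambda\}$. For large $R$ we therefore have
\[
[-w]\subset A_i\subset[w],\qquad w:=2\chi_{\{\dist(\cdot,\Gamma)\le3\}}+\gamma\Phi\le4\Phi.
\]

\step{Step 3: Flattening.} Let $\bar u(t):=\sqrt{R^2-4t}-R$ describe the shrinking sphere. We rescale parabolically by $\lambda$ and apply Lemma~\ref{lem:lin} with $u=\bar u$, $b=4$, $r=1$, $h=4/\lambda$, and $w_\pm=\pm w/\lambda$. This is possible if $\lambda$ and $R$ are large. We may assume $3/\lambda\le\gamma$. In the rescaled variables, the $2\gamma$-neighborhood of $\Gamma$ has area at most $C\gamma$ in every unit ball, so~\eqref{eq:thin} bounds both sides of~\eqref{eq:heat} by $C\gamma h\Phi$.

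In the original variables, this means that the flows of $A_1$ and $A_2$ are smooth up to time $4\lambda^2$. On $[\lambda^2,4\lambda^2]$ they are given by functions $u_1^0$ and $u_2^0$ with
\begin{equation}\label{eq:flat0}
|u_i^0-\bar u|\le\tfrac12h_0\Phi,\qquad h_0:=C\gamma.
\end{equation}
After rescaling by $\lambda$, these solutions are $C/\lambda$-flat.

\step{Step 4: Infinitely many exchanges.} Define
\[
\lambda_k:=2^{-k}\lambda,\qquad h_k:=4^{-k}h_0,\qquad s_0:=2\lambda^2,\qquad s_{k+1}:=s_k+\lambda_k^2.
\]
Then $s_k\uparrow s_\infty=\frac{10}3\lambda^2$. Suppose that $u_1^k$ and $u_2^k$ are solutions on $I_k:=[s_k-\lambda_k^2,s_k+2\lambda_k^2]$ which satisfy $|u_1^k-u_2^k|\le h_k\Phi$ and are $\delta_1$-flat after rescaling by $\lambda_k$. We apply Lemma~\ref{lem:swap} at time $s_k$ and scale $\lambda_k$, with $h=h_k/\lambda_k$. It produces two new flows which start at time $s_k$. On
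\[
[s_k+\tfrac14\lambda_k^2,s_k+2\lambda_k^2]\supset I_{k+1}
\]
they are given by functions $u_1^{k+1}$ and $u_2^{k+1}$ with $|u_1^{k+1}-u_2^{k+1}|\le h_{k+1}\Phi$.

By~\eqref{eq:contract}, the flatness constant at scale $\lambda_{k+1}$ exceeds the one at scale $\lambda_k$ by at most $C_1h_k/\lambda_k$. These increments sum to at most $C/\lambda$. Hence the induction never stops if $\lambda$ is large. Summing~\eqref{eq:contract} also gives
\begin{equation}\label{eq:nearsphere}
|u_i^k-\bar u|\le C\Phi\quad\text{on }I_k.
\end{equation}

Let $X_0(t)$ be the symmetric difference of the two current flows: those of $A_1$ and $A_2$ on $[0,s_0]$, and those produced by the $k$-th exchange on $[s_k,s_{k+1}]$. By~\eqref{eq:same}, $X_0$ is continuous at the times $s_k$. On $[s_k,s_{k+1}]$ its volume is at most $Ch_k\int_S\Phi$. Thus $X_0$ remains continuous in $L^1$ when we set $X_0(t):=\emptyset$ for $t\ge s_\infty$.

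\step{Step 5: The energy balance.} By~\eqref{eq:walls}, rescaled, all exchanges together create an area of at most
\[
\sum_{k\ge0}C_1\frac{h_k}{\lambda_k}\int_S\Phi\le C\gamma\Lambda.
\]
We fix $\gamma$ so that this is at most $\Lambda$. Between exchanges, both sheets satisfy the energy inequality. By~\eqref{eq:start}, the sum of their perimeters and of their accumulated dissipations therefore never exceeds
\begin{equation}\label{eq:budget}
8\pi R^2-6\Lambda+P(G).
\end{equation}
By Lemma~\ref{lem:super}, $X_0$ is an analytic BV solution with $X_0(0)=G$, and~\eqref{eq:budget} also bounds $P(X_0(t))+D(X_0;0,t)$.

On the other hand,~\eqref{eq:nearsphere} shows that $[u_i^k(s_k)]$ has volume at least $\frac{4\pi}3(R^2-4s_k)^{3/2}-C\lambda\Lambda$. For large $R$, the isoperimetric inequality gives
\[
P([u_i^k(s_k)])\ge4\pi R^2-16\pi s_\infty-1.
\]
We subtract these two perimeters from~\eqref{eq:budget} and let $k\to\infty$. Since $32\pi s_\infty+2\le400\lambda^2=\Lambda$, we obtain
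\begin{equation}\label{eq:gain}
D(X_0;0,s_\infty)\le P(G)-5\Lambda.
\end{equation}

Finally, we define
\[
X(t):=X_0(t)\sd F_t(Y_1)\sd\cdots\sd F_t(Y_8).
\]
Then $X(0)=Z$. The sets $Y_i$ lie in a cylinder of radius $2$ and are extinct after time $2$, so $X(\tau)=\emptyset$ for $\tau:=s_\infty$. Lemmas~\ref{lem:super} and~\ref{lem:mc}, together with~\eqref{eq:trim}, \eqref{eq:budget}, and~\eqref{eq:gain}, give~\eqref{eq:advance} with $C_*:=8\pi R^2$, as well as~\eqref{eq:profit}.
\end{proof}

\section{Mean convex flow with infinitely many cuts}\label{sec:cuts}

In this section, $K_t$ and $T$ are as in Theorem~\ref{thm:main}(ii). Since $\bigcup_{t>T}K_t=\inte K_T$, the set $K_T$ has interior points. We also note that there is $c_0>0$ with
\begin{equation}\label{eq:speed}
K_{t+h}+v\subset K_t\quad\text{for all }t,h\ge0\text{ and }|v|\le c_0h.
\end{equation}
Indeed, this holds for $t=0$ and small $h$ because $H>0$. It extends to all $t$ by comparison and to all $h$ by iteration.

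A point of $\partial K_T$ is called \emph{regular} if the flow is smooth near it up to time $T$. We use two results of Haslhofer and Kleiner~\cite{HK}. Their \emph{curvature estimate} provides $c,C>0$ such that, if $p$ is regular with $H(p)\le1/r$ and $r\le c$, then all points of $\partial K_T\cap B_{cr}(p)$ are regular and satisfy $|\II|\le C/r$. Their \emph{global convergence theorem} states that, if regular points $p_i$ satisfy $H(p_i)\to\infty$, then the flows rescaled by $H(p_i)$ around $(p_i,T)$ subconverge smoothly on $\R^3\times(-\infty,0]$ to a noncollapsed ancient flow of convex sets.

\begin{lemma}[Necks of all small radii]\label{lem:necks}
For every small $r>0$ there are a regular point $p_r\in\partial K_T$ with $H(p_r)=1/r$ and a rigid motion $\Psi_r$ with $|\Psi_r(p_r)|\le2r$, such that $r^{-1}\Psi_r(K_T)\to\mathcal C$ smoothly on compact sets as $r\to0$.
\end{lemma}

\begin{proof}
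Since $K_T$ has interior points, $\Ha^2(\partial K_T)>0$. By Proposition~\ref{prop:white}(b), regular points exist. Let $\Sigma$ be a connected component of the set of regular points. By the curvature estimate, the sublevel sets of $H$ on $\Sigma$ are compact.

The function $H$ is unbounded on $\Sigma$. Otherwise $\Sigma$ would be a closed surface, and the smooth limit of a component of $\partial K_t$ as $t\uparrow T$. But $\partial K_t$ is connected for $t<T$, since $K_0$ is connected and, being mean convex, has no cavities. So the flow would not be singular at time $T$.

Fix $p\in\Sigma$. By the compactness of sublevel sets, there is a shortest path in $\Sigma$ from $p$ to $\{H\ge r^{-2}\}$. Choose $p_r$ on this path with $H(p_r)=1/r$, and consider any subsequential limit $\hat K_t$ of the flows rescaled around $(p_r,T)$. The rescaled mean curvatures at the two ends of the path tend to $0$ and to $\infty$. The point $p$ has a fixed neighborhood of bounded curvature, and the convergence is smooth. Hence both ends escape to infinity, and the convex surface $\partial\hat K_0$ contains a geodesic line.

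By the splitting theorem, $\partial\hat K_0$ is flat, so $\hat K_0$ contains a straight line. Then so do the larger convex sets $\hat K_t$, $t\le0$, and the flow is the product of a line with a convex ancient curve shortening flow. The latter is noncollapsed and not flat, so it is a shrinking circle~\cite{BLT}. Its radius at time $0$ equals one, because $H=1$ at the base point.
\end{proof}

Fix $q,\eta\in(0,1)$ and define
\[
r_j:=q^j,\qquad\ell_j:=\eta r_j,\qquad t_j:=T+\tfrac12(1-\eta^2)r_j^2,\qquad O_j:=\Psi_{r_j}^{-1}(\ell_jO).
\]
A cylinder of radius $r_j$ at time $T$ has radius $\ell_j$ at time $t_j$. The times $t_j$ decrease to $T$. We say that a set $K$ \emph{has a neck at $j$} if $\ell_j^{-1}\Psi_{r_j}(K)$ has an $\eps_*$-neck.

On any fixed multiple of the ball $B_{r_j}(p_{r_j})$, the mean curvature of $\partial K_T$ equals $(1+o(1))/r_j$ as $j\to\infty$. Since $H(p_{r_i})\ge1/(qr_j)$ for $i>j$, this implies
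\begin{equation}\label{eq:sep}
\inf_{i>j}\ r_j^{-1}\dist(O_i,p_{r_j})\to\infty\quad\text{as }j\to\infty.
\end{equation}

\begin{proposition}\label{prop:cuts}
For sufficiently large $J$ there are compact sets $(L_t)_{t\ge T}$, with $L_T=K_T$ and $L_t\subset K_t$, which have the following properties. Here $t_{J-1}:=\infty$.
\begin{enumerate}[(a)]
\item For $j\ge J$, the set $L_{t_j}$ is admissible and has a neck at $j$. The set $L_{t_j}\setminus O_j$ is admissible, and
\[
L_t=F_{t-t_j}(L_{t_j}\setminus O_j)\quad\text{for }t_j<t\le t_{j-1}.
\]
\item One has $L_t\to K_T$ in $L^1$ as $t\downarrow T$. With $Z_j:=L_{t_j}\cap\overline{O_j}$, and with $D(L;T,t)$ denoting the total dissipation between the cuts, one has
\begin{equation}\label{eq:Lenergy}
P(L_t)+D(L;T,t)+\sum_{j\ge J,\ t_j<t}\big(P(Z_j)-16\ell_j^2\big)\le P(K_T)\quad\text{for all }t>T.
\end{equation}
\end{enumerate}
\end{proposition}

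\begin{proof}
\textit{Step 1: A single cut.} Let $K$ be admissible with an $\eps_*$-neck, and let $Y:=K\setminus O$. We claim that $Y$ is admissible and that
\begin{equation}\label{eq:onecut}
F_h(Y)\cap\overline O=\emptyset\quad\text{for all }h>0,\qquad P(Y)+P(K\cap\overline O)\le P(K)+16.
\end{equation}
The cut is made along two discs of area at most $4$, in a region where $\partial K$ is a $C^1$ graph. This gives the perimeter bound and the identity $\Ha^2(\partial Y)=P(Y)$. For the remaining claims, consider
\[
U:=\{x^2+z^2\le4,\ 0\le y\le\Lambda+3\},\qquad W:=\{x^2+z^2\le4,\ \Lambda+1\le y\le\Lambda+4\}.
\]
For small $h$, the set $F_h(Y)\subset K$ meets $\partial U$ only in the interior of $F_h(W)$. Hence $F_h(W)\cup(F_h(Y)\cap U)$ is locally a union of set-theoretic subsolutions, and thus is itself a subsolution. It starts from $W$, so it is contained in $F_h(W)\subset\inte W$. Together with the same argument for $y\le0$, this shows that $F_h(Y)\subset\inte K\setminus\overline O\subset\inte Y$ for small $h$. The semigroup property extends this to all $h>0$.

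\step{Step 2: Finitely many cuts.} For $k\ge J$, let $K^k_t$ be obtained by following the level set flow from $K_T$ and removing $O_k,O_{k-1},\dots,O_J$ at the times $t_k,t_{k-1},\dots,t_J$. At a time $t_j$, the symbol $K^k_{t_j}$ denotes the set before the removal. We claim that, if $J$ is large, then $K^k_{t_j}$ has a neck at $j$ for all $k\ge j\ge J$, even with the $C^2$-norm in place of the $C^1$-norm.

If not, there are pairs $k\ge j$ with $j\to\infty$ for which the claim fails at $j$ but holds at $k,\dots,j+1$. Consider the flows in which only the cuts $k,\dots,j+1$ are made. By Step~1 and Lemma~\ref{lem:mc}, they are decreasing in time, and their boundaries are Brakke flows away from the cuts. Apply $\Psi_{r_j}$ and rescale parabolically by $r_j$ around time $T$. By Lemma~\ref{lem:necks}, the initial sets converge smoothly to $\mathcal C$. By~\eqref{eq:sep}, the cuts leave every compact set.

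We compare from inside with long convex capped cylinders, and from outside with the strict supersolutions
\[
\{x^2+z^2+2t\le1+\beta(1+y^2+3t)\},\qquad\beta>0\text{ small}.
\]
This shows that the rescaled sets converge locally uniformly to $\{x^2+z^2\le1-2t\}$ for $0\le t<\frac12$, and that they have left any given compact set by the time $t=1$.

By the compactness theorem for integral Brakke flows~\cite{Ilmanen}, the boundaries subconverge to a Brakke flow supported on the shrinking cylinder. By the constancy theorem, its multiplicity is constant in space for almost every time. This multiplicity is at least one by lower semicontinuity of the perimeter, and at most one by the monotonicity formula. Brakke's regularity theorem~\cite{Brakke,KT,Tonegawa} now gives smooth convergence for $0<t<\frac12$. At $t=\frac12(1-\eta^2)$ we obtain a contradiction, and the claim follows.

The case $k=j$ concerns the uncut flow. After enlarging $J$, the argument therefore also shows that for $j\ge J$
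\begin{equation}\label{eq:uncut}
K_{t_j}\text{ has a neck at }j,\qquad K_{T+r_j^2}\cap\overline{O_j}=\emptyset.
\end{equation}

\step{Step 3: The limit.} The sets $K^k_t$ decrease with $k$, and we define $L_t:=\bigcap_kK^k_t$. The level set flow commutes with decreasing intersections of compact sets, which gives the formula for $L_t$ in~(a). By Step~2 and the Arzel\`a--Ascoli theorem, $L_{t_j}$ has a neck at $j$.

It remains to show that mean convexity is not lost in the limit. Fix $h>0$. We claim that there is $\eps\in(0,c_0h]$ with
\begin{equation}\label{eq:away}
\dist(K^k_{t_j+h},O_j)\ge\eps\quad\text{for all }k\ge j\ge J.
\end{equation}
If $r_j^2\le h/2$, then $K_{t_j+h/2}$ misses $O_j$ by~\eqref{eq:uncut}, so~\eqref{eq:speed} gives the lower bound $c_0h/2$. For each of the finitely many other $j$, the set $K^k_{t_j+h}$ is contained in $F_h(K_{t_j}\setminus O_j)$. This compact set does not depend on $k$, and it is disjoint from $\overline{O_j}$ by~\eqref{eq:onecut} and~\eqref{eq:uncut}. This proves~\eqref{eq:away}.

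Now let $|v|<\eps$. The family $t\mapsto K^k_{t+h}+v$ is a subsolution. By~\eqref{eq:speed} it is contained in $K_T$ at time $T$, and by~\eqref{eq:away} it misses $O_j$ at time $t_j$. Induction over the cuts gives $K^k_{t+h}+v\subset K^k_t$ for all $t\ge T$. Hence $L_{t+h}\subset\inte L_t$. It follows that $L_s$ is mean convex whenever $s>T$ is not a cut time. Thus $L_{t_j}$ is a positive-time slice of a mean convex flow, and so it is admissible. By Step~1, the same holds for $L_{t_j}\setminus O_j$. This proves~(a).

\step{Step 4: Proof of (b).} A compact ball in $\inte K_T$ is disjoint from $O_j$ for all large $j$. Its flow therefore stays in $L_t$ for a short time. This gives the convergence in $L^1$. By Lemma~\ref{lem:mc}, \eqref{eq:onecut}, and lower semicontinuity,
\[
P(L_s)\le\liminf_{k\to\infty}P(K^k_s)\le P(K_T)+16\sum_{t_j<s}\ell_j^2,
\]
so that $\limsup_{s\downarrow T}P(L_s)\le P(K_T)$. Between times $s>T$ and $t$ there are only finitely many cuts. We add the corresponding inequalities from Lemma~\ref{lem:mc} and~\eqref{eq:onecut}, and let $s\downarrow T$. The result is~\eqref{eq:Lenergy}.
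\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:equality}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We split the proof into three steps.

\step{Step 1: Uniqueness in case (i).} Here $K_T$ has empty interior. It consists of singular points, so $\Ha^2(K_T)=0$ by Proposition~\ref{prop:white}(b). We can cover it by finitely many open balls, compactly contained in $\inte K_0$, whose total perimeter is arbitrarily small. Their union contains $K_t$ for $t$ close to $T$. Proposition~\ref{prop:white}(a) gives $P(K_t)\to0$ as $t\uparrow T$, and so the smooth flow dissipates exactly $P(K_0)$.

By \cite[Theorem~2]{HL}, every De~Giorgi type varifold solution with the given initial data coincides with the smooth flow, with multiplicity one, for almost every $t<T$. Then~\eqref{eq:DG} forces $\omega_t=0$, and hence $\chi(\cdot,t)=0$, for almost every $t>T$. Conversely, $(K_t)$ is a solution by Lemma~\ref{lem:mc}.

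\step{Step 2: A solution with a strict energy inequality.} Assume case~(ii). We first choose $q$ close to $1$ and then $\eta$ small, such that
\begin{equation}\label{eq:choice}
\frac{q^2}{1-q^2}\ge C_*+17,\qquad\tau\eta^2<\tfrac12(1-\eta^2)(q^{-2}-1).
\end{equation}
Let $L_t$ and $Z_j$ be given by Proposition~\ref{prop:cuts}. Let $X_j$ be the solution from Theorem~\ref{thm:neck}, rescaled by $\ell_j$, which starts from $Z_j$ at time $t_j$. It vanishes at time $t_j+\tau\ell_j^2$, which is smaller than $t_{j-1}$ by the second condition in~\eqref{eq:choice}. We extend it by the empty set and define
\[
E(t):=\begin{cases}K_t&\text{for }0\le t\le T,\\ L_t\sd X_j(t)&\text{for }t_j<t\le t_{j-1},\ j\ge J.\end{cases}
\]
This family is continuous in $L^1$ at each time $t_j$, because $L_{t_j}=(L_{t_j}\setminus O_j)\sd Z_j$. It is continuous at time $T$ by Proposition~\ref{prop:cuts}(b) and the bound $|X_j(t)|\le C\ell_j^3$.

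Let $t_j<t\le t_{j-1}$. The solutions $X_i$ with $i>j$ are extinct and obey~\eqref{eq:profit}, while $X_j$ obeys~\eqref{eq:advance}. By Lemma~\ref{lem:super}(i), \eqref{eq:Lenergy}, and the first condition in~\eqref{eq:choice},
\begin{align*}
P(E(t))+D(E;T,t)&\le P(L_t)+D(L;T,t)+\sum_{i>j}\big(P(Z_i)-\Lambda\ell_i^2\big)+P(Z_j)+C_*\ell_j^2\\
&\le P(K_T)-(\Lambda-16)\sum_{i>j}\ell_i^2+(C_*+16)\ell_j^2\\
&\le P(K_T)-\ell_j^2.
\end{align*}
With $c:=q^2\eta^2$ and $\tau_0:=t_J-T$, we have $\ell_j^2\ge2c\min\{t-T,\tau_0\}$. By Lemma~\ref{lem:super}(ii), $E$ is an analytic BV solution on $[0,\infty)$. Adding the energy inequality of Lemma~\ref{lem:mc} on $[0,T]$, we see that $E$ is dissipative and satisfies~\eqref{eq:strict} with $2c$ in place of $c$.

\step{Step 3: The second solution.} Let $B$ be the closed ball of radius $\varrho$ around $x_*$, and let $B^+$ and $B^-$ be two complementary closed half-balls. For $s:=t-t_*+\varrho^2/8\ge0$ we set
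\[
E''(t):=F_s(B)\sd F_s(B^+)\sd F_s(B^-),
\]
and for $s<0$ we set $E''(t):=\emptyset$. Since $B\sd B^+\sd B^-$ is a null set, Lemmas~\ref{lem:super} and~\ref{lem:mc} show that $E''$ is an analytic BV solution with
\[
P(E''(t))+D(E'';0,t)\le P(B)+P(B^+)+P(B^-)=10\pi\varrho^2.
\]
At time $t_*$, the ball has not yet vanished, while the two half-balls have moved away from $x_*$. So $E''(t_*)$ contains a neighborhood of $x_*$. We choose $\varrho$ so small that
\[
\varrho^2/8\le(t_*-T)/2,\qquad10\pi\varrho^2\le c\min\{(t_*-T)/2,\tau_0\}.
\]
Then $E':=E\sd E''$ is an analytic BV solution which agrees with $K_t$ for $t\le T$ and satisfies~\eqref{eq:strict}. Finally, $E(t_*)\sd E'(t_*)=E''(t_*)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equality}]
Let $E$ be either of the two solutions, and define its energy defect
\[
\mathcal S(t):=P(K_0)-P(E(t))-D(E;0,t).
\]
It vanishes for $t<T$. For $t>T$, it satisfies $c\min\{t-T,\tau_0\}\le\mathcal S(t)\le P(K_0)$. Let $\varrho(t):=\varrho_0e^{t-T}$. We take $\varrho_0$ so large that $B_{\varrho_0}(0)$ compactly contains all the sets $E(t)$ and that
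\[
\int_T^t2\varrho^{-2}P(K_0)\,ds\le c\min\{t-T,\tau_0\}\quad\text{for all }t>T.
\]
Let $I$ solve $I'=2\varrho^{-2}(\mathcal S-I)$ with $I(T)=0$. Then $0\le I(t)\le\int_T^t2\varrho^{-2}\mathcal S\,ds\le\mathcal S(t)$, so that $m:=\mathcal S-I$ is non-negative.

For $t>T$, we add to the varifold $|\nabla\chi|\otimes\delta_n$ the sphere $\partial B_{\varrho(t)}(0)$ with constant density and total mass $m(t)$, giving equal weight to its two orientations. This does not change the first moment. On the added sphere we have $|\mathbf H|=2/\varrho$, and we set $V:=0$ there, so the transport equation is unchanged. The left-hand side of~\eqref{eq:DG} becomes
\[
P(E(t))+D(E;0,t)+m(t)+\int_T^t2\varrho^{-2}m\,ds=P(K_0)-\mathcal S(t)+m(t)+I(t)=P(K_0).\qedhere
\]
\end{proof}

\end{document}
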